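# Semirandom planted clique with a monotone adversary: a polynomial-time algorithm and the sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Feige–Kilian model, a $k$-clique is planted in $G(n,p)$. An adversary then deletes any edges leaving the clique and rewrites the rest of the graph. The best known polynomial-time algorithm needs $k\ge n^{1/2+\varepsilon}$. We give one that works for $k\ge\sqrt{n\log\log\cdots\log n}$, with any fixed number of logarithms. For $k=\Omega(\sqrt n)$ it runs in time $n^{O(\log^* n)}$. We also determine the threshold for finding a list of $O(n/k)$ cliques that contains the planted one. It is $k_*=\sqrt{\tfrac12 n\log_{1/p}n}$: above it the task takes polynomial time, and below it the task is information-theoretically impossible.

## 1. Introduction

Fix a rational $p\in(0,1)$. The model of Feige and Kilian [FK01] is as follows. Let $|V|=n$, and let $S\subseteq V$ be a uniformly random $k$-set. Let $B=(B_{uv})_{u\in S,\,v\notin S}$ have independent Bernoulli$(p)$ entries. A graph $G$ on $V$ is **admissible** if

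- $S$ is a clique of $G$, and
- every edge $uv$ with $u\in S$ and $v\notin S$ has $B_{uv}=1$.

An adversary sees $S$ and $B$ and chooses any admissible $G$. Given $G$ and $k$, we must output a list of $k$-cliques that contains $S$. A list of size about $n/k$ is unavoidable, since $G$ may be a disjoint union of $k$-cliques. In the easier *deletion-free* model, the cut of $S$ must equal $B$.

### Previous results

The following polynomial-time guarantees are known for $p=1/2$.

| Reference | Clique size, up to constants | Deletions allowed? |
|---|---|---|
| Feige, Kilian [FK01] | $n$ | yes |
| Charikar, Steinhardt, Valiant [CSV17] | $n^{2/3}\log^{1/3}n$ | no |
| McKenzie, Mehta, Trevisan [MMT20] | $n^{2/3}$ | yes |
| Buhai, Kothari, Steurer [BKS23] | $n^{1/2+\varepsilon}$, in time $n^{O(1/\varepsilon)}$ | yes |
| Błasiok, Buhai, Kothari, Steurer [BBKS24] | $\sqrt n\log^2n$ | no |
| Guruswami, Wang [GW25] | $\sqrt{n\log n}$ | no |

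Feige [Fei20] asked whether the full model can be solved efficiently near $k=\sqrt n$, the conjectured limit even without an adversary. At $k=\sqrt n\operatorname{polylog}n$, the best known running time was $n^{O(\log n/\log\log n)}$ [BKS23]. That algorithm certifies the absence of bicliques, and [BKS23] gives low-degree evidence that such certificates cannot be improved. For this reason [BBKS24] raised the possibility that deletions shift the computational threshold.

Steinhardt [Ste17] showed that lists of size $O(n/k)$ are impossible for $k=o(\sqrt n)$, even without deletions. He conjectured that the true threshold in the deletion-free model has order $\sqrt{n\log n}$.

### New results

Let $\log^*x$ be the number of applications of $\log_2$ needed to bring $x$ to at most $1$. Write "whp" for "with probability $1-o(1)$".

**Theorem 1.** Fix $\varepsilon>0$. There is a deterministic algorithm that, given $G$ and $k\ge\varepsilon\sqrt n$, runs in time
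$$n^{O(1+\log^*n-\log^*(k^2/n))}$$
and outputs a list of $k$-cliques. Whp over $B$, the list contains $S$ for every admissible $G$.

The running time is therefore polynomial when $k^2/n$ is at least any fixed iterated logarithm of $n$. This settles the $\tilde O(\sqrt n)$ form of Feige's question. It also improves on [GW25] in the deletion-free model.

**Theorem 2.** Let $k_*=\sqrt{\tfrac12n\log_{1/p}n}$, and fix $\varepsilon,\delta\in(0,1)$.

**(a)** If $k\ge(1+\delta)k_*$, a polynomial-time algorithm outputs at most $(1+o(1))\frac{n/k}{1-k_*^2/k^2}$ cliques, and whp $S$ is among them.

**(b)** There is $\gamma=\gamma(p,\delta)>0$ such that the following holds for $\varepsilon\sqrt n\le k\le(1-\delta)k_*$. Against a suitable adversary, every algorithm that outputs at most $n^\gamma\cdot n/k$ sets includes $S$ with probability $o(1)$, whatever its running time.

Two questions remain open. At $k=\Theta(\sqrt n)$ our running time is $n^{O(\log^*n)}$, which is not polynomial. Also, Theorem 2(b) uses deletions, so it proves the Feige–Kilian analogue of Steinhardt's conjecture and not the deletion-free statement.

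### Ideas and credit

We start from the method of Göbel, Ruff and Schiller [GRS25] for random intersection graphs. They pass to the common neighbourhood of a few clique vertices, a device going back to [AKS98]. There they use *balancedness*: products of centred adjacency vectors are nearly orthogonal. A large common block of ones contradicts this, by a Gram-matrix inequality from [BKS23]. They observe that near-orthogonality is needed only for most pairs.

In our model the adversary can destroy balancedness, so we **impose it**. For each tuple $T$ in turn, a convex program finds a vector that is nearly orthogonal to most earlier vectors and is as close as possible to $1$ on the common neighbourhood of $T$. For tuples inside $S$, one of two things happens.

- The residual of some program is close to the indicator of the clique.
- The Gram inequality shows that the rare exceptional pairs concentrate on the clique. This yields a vertex set in which the clique is much denser, and we repeat.

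As in [BBKS24], the analysis uses a pseudorandom property of $B$ that is never certified. Lemma 3 is a relative of the $\ell_1$ estimate in [GW25]. The hard instance for Theorem 2(b) is a modified random intersection graph.

## 2. Properties of the random cut

Throughout, $k\ge\varepsilon\sqrt n$ and $n$ is large. Constants may depend on $p,\varepsilon,\delta$, and we do not optimise them. Fix a rational $\kappa$ with $0<\kappa\le(1-p)/4$, and put
$$r=24,\qquad K=\lceil(1-p)^{-r}\rceil,\qquad \theta=\kappa^2/100.$$
Let $N[u]$ be the closed neighbourhood of $u$ in $G$. Let $\Gamma(T)=\bigcap_{u\in T}N[u]$, with $\Gamma(\emptyset)=V$.

For $T\in\binom Sr$, define $\xi_T\in[-K,K]^V$ by
$$\xi_T(v)=\prod_{u\in T}\frac{B_{uv}-p}{1-p}\quad(v\notin S),\qquad \xi_T(v)=0\quad(v\in S).$$
The algorithm cannot see these vectors. However, in every admissible graph,
$$S\subseteq\Gamma(T)\qquad\text{and}\qquad \xi_T=1\text{ on }\Gamma(T)\setminus S.\tag{1}$$

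For a nonempty family $\mathcal A\subseteq\binom Sr$, let $a_{\mathcal A}$ be the average of $\xi_T$ over $T\in\mathcal A$.

**Lemma 3.** There is a constant $C$ such that whp, for all $\mathcal A\subseteq\binom Sr$ with $|\mathcal A|\ge n$ and all $W\subseteq V$,
$$\sum_{v\in W}|a_{\mathcal A}(v)|\le C\,(n|W|)^{1/4}\sqrt L,\qquad\text{where } L=\ln\frac{e\binom kr}{|\mathcal A|}.$$

*Proof.* We first show that almost all small families behave well. We then compare $\mathcal A$ with a random small subfamily, as in Maurey's empirical method.

Fix $\mathcal M\subseteq\binom Sr$ of size $m$. The variables $a_{\mathcal M}(v)$, $v\notin S$, are independent. Distinct products $\xi_T(v)$ are orthogonal, so $\mathbb E\,a_{\mathcal M}(v)^2\le K^2/m$. By hypercontractivity [O'D14, Chapter 10], a degree-$r$ polynomial $P$ in independent Bernoulli$(p)$ variables satisfies $\mathbb EP^4\le C_{p,r}(\mathbb EP^2)^2$. Hence $\mathbb E\,a_{\mathcal M}(v)^4\le C_0/m^2$ for a constant $C_0$.

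Call $\mathcal M$ *$j$-bad* if at least $j/2$ vertices satisfy
$$|a_{\mathcal M}(v)|>C_1(n/j)^{1/4}/\sqrt m.\tag{2}$$
Each vertex satisfies (2) with probability at most $C_0j/(C_1^4n)$. For a large enough constant $C_1$, the probability that $\mathcal M$ is $j$-bad is therefore at most $(2eC_0/C_1^4)^{j/2}\le e^{-3j}$.

Let $j_0=\lceil2+2r\ln n\rceil$. By Markov's inequality and a union bound, the following holds whp:

> For all $1\le m\le n$ and $j_0\le j\le n$, at most an $e^{-2j}$ fraction of the $m$-element families are $j$-bad.

Assume this. Fix $\mathcal A$ and $j$ with $j_0\le j\le n$, and note that $1\le L\le j_0/2$. Put $m=\lfloor j/(2L)\rfloor$, so that $j/(4L)\le m\le|\mathcal A|/2$. The fraction of $m$-element families that lie inside $\mathcal A$ is at least
$$\Big(\frac{|\mathcal A|}{2\binom kr}\Big)^m\ge e^{-Lm}\ge e^{-j/2}.$$
So a uniformly random $m$-element subfamily $\mathcal M\subseteq\mathcal A$ is $j$-bad with probability at most $e^{-3j/2}<1/2$.

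For each $v$, Chebyshev's inequality for sampling without replacement gives
$$|a_{\mathcal M}(v)-a_{\mathcal A}(v)|\le2K/\sqrt m\tag{3}$$
with probability at least $3/4$. Consider the $j$ vertices with the largest values of $|a_{\mathcal A}(v)|$. With probability at least $1/2$, at most $j/2$ of them violate (3). Hence, for some $\mathcal M$, one of them satisfies (3) and does not satisfy (2). The $j$-th largest value of $|a_{\mathcal A}(v)|$ is thus at most
$$\frac{(C_1+2K)(n/j)^{1/4}}{\sqrt m}\le2(C_1+2K)\,n^{1/4}j^{-3/4}\sqrt L.$$
Sum this over $j_0\le j\le|W|$. The terms with $j<j_0$ contribute at most $Kj_0=O(n^{1/4})$. ∎

**Corollary 4.** There is a constant $c>0$ such that whp, for all nonempty $W\subseteq V$, all $f\in[-K,K]^W$ and all $x>0$,
$$\#\Big\{T\in\tbinom Sr:\ \langle\xi_T|_W,f\rangle>x\Big\}\le n+e\tbinom kr\exp\Big(-\frac{cx^2}{\sqrt{n|W|}}\Big).$$

*Proof.* Let $\mathcal A$ be the family being counted. If $|\mathcal A|\ge n$, then $x<\langle a_{\mathcal A}|_W,f\rangle\le KC(n|W|)^{1/4}\sqrt L$. Rearranging gives the bound. ∎

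The next procedure turns an approximation of part of $S$ into $S$ itself.

**Clean$(X,s)$.** Let $Y=\{v:|N[v]\cap X|\ge(1-\kappa)s\}$. Return $\{v:|N[v]\cap Y|\ge k\}$.

**Lemma 5.** Whp the following hold for every admissible $G$.

1. Every $v\notin S$ has at most $(p+\kappa)k$ neighbours in $S$.
2. If $A\subseteq S$, $|A|=s\ge\ln^2n$ and $|X\triangle A|\le\kappa s$, then Clean$(X,s)=S$.

*Proof.* Part 1 follows from Hoeffding's inequality and a union bound.

Similarly, the probability that some $x\times y$ submatrix of $B$ has density at least $p+\kappa$ is at most $n^{x+y}e^{-2\kappa^2xy}$. So whp there is no such submatrix with $x,y\ge\ln^2n$.

In part 2 we have $S\subseteq Y$. Every $v\in Y\setminus S$ has at least $(1-2\kappa)s\ge(p+\kappa)s$ neighbours in $A$, so $|Y\setminus S|<\ln^2n$. A vertex outside $S$ therefore has $|N[v]\cap Y|\le(p+\kappa)k+\ln^2n<k$. A vertex of $S$ has $|N[v]\cap Y|\ge k$. ∎

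## 3. One round of the algorithm

Let $\psi$ vanish on $(-\infty,1]$, satisfy $\psi(h+1)=h^{12}$ for integers $h\ge0$, and be linear between consecutive integers. It is convex, and
$$(x-1)_+^{12}\le\psi(x)\le\sum_{h=1}^{\infty}h^{12}\,\mathbf 1[x>h].\tag{4}$$

**Round$(W,s,J)$.** The input is a set $W\subseteq V$ of size $w\ge r$ and integers $s,J\in[n]$. Order the $r$-subsets of $W$ arbitrarily. For each $T$ in this order, do the following.

1. Let
$$\mathcal C_T=\Big\{f\in[-K,K]^W:\ \sum_{T'<T}\psi\Big(\frac{\langle f,\tilde f_{T'}\rangle}{\theta s}\Big)\le\frac1J\binom wr\Big\}.$$
Find $f_T\in\mathcal C_T$ minimising $\sum_{v\in\Gamma(T)\cap W}(1-f(v))^2$. Obtain $\tilde f_T$ by rounding each coordinate of $f_T$ towards zero to a multiple of $1/n$.

2. Output the **guess** $X_T=\{v\in\Gamma(T)\cap W:f_T(v)\le1/2\}$.

3. Define $F_T:W^r\to\mathbb R_{\ge0}$ by
$$F_T(u_1,\dots,u_r)=\Big(\frac{\langle f_T,\tilde f_{T'}\rangle}{\theta s}-1\Big)_+$$
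if $T'=\{u_1,\dots,u_r\}$ is an $r$-set preceding $T$, and by $0$ otherwise. For $U\in W^i$ with $0\le i\le r$, let
$$H_T(U)=\big(\mathbb E_{U'\in W^{r-i}}\,F_T(U,U')^{12}\big)^{1/12}.$$
For every $U$ of length less than $r$, output as **successors** all nonempty sets of the form $\{v\in W:H_T(U,v)\ge\tau\}$.

This takes polynomial time. The set $\mathcal C_T$ contains $0$. On the relevant range, $\psi$ is a maximum of $O(n)$ affine functions. With one auxiliary variable for each $T'$, step 1 is thus a convex quadratic program with linear constraints, which can be solved exactly in polynomial time [KTK80]. The rounding keeps the bit length of all these programs polynomial. In step 3 the numbers $H_T(U,v)^{12}$ are rational, and each pair $(T,U)$ gives at most $w$ successors.

We measure progress by the potential
$$\Phi(W)=\frac{k^2}{|W|}\Big(\frac{|W\cap S|}{k}\Big)^6.$$
Note that $\Phi(V)=k^2/n$, and that $\Phi(W)\le k$ for every nonempty $W$.

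**Proposition 6.** There is a constant $\Phi_0\ge1$ with the following property. Suppose that $B$ satisfies the conclusion of Corollary 4, that $G$ is admissible, and that $\Phi:=\Phi(W)\ge\Phi_0$. Put
$$A=W\cap S,\qquad s=|A|,\qquad J=\min\{n,\lfloor\exp(\Phi^{1/3})\rfloor\}.$$
Then Round$(W,s,J)$ outputs at least one of the following:

- a guess $X$ with $|X\triangle A|\le\kappa s$;
- a successor $W'$ with $\Phi(W')\ge2^{-13}J^{1/24}\,\Phi$.

*Proof.* Let $w=|W|$ and $z=k/s\ge1$. From $\Phi=s^6/(k^4w)\ge1$ and $w\ge s$ we get
$$s\ge k^{4/5}\ge n^{1/3},\qquad w\le s^2,\qquad \frac{s^2}{\sqrt{nw}}=\frac k{\sqrt n}\,z\sqrt\Phi\ge\varepsilon z\sqrt\Phi.\tag{5}$$
In this proof, all vectors are restricted to $W$.

**Step 1: the hidden vector is often feasible.** We claim that every $f\in[-K,K]^W$ satisfies
$$\mathbb E_{T\in\binom Ar}\ \psi\Big(\frac{\langle\xi_T,f\rangle}{\theta s}\Big)\le\frac1{2J}.\tag{6}$$
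Put $b=c\theta^2\varepsilon\sqrt\Phi$, which is at least $1$ when $\Phi_0$ is large. We have $\langle\xi_T,f\rangle\le K^2s^2$ and $\binom kr/\binom sr\le(2z)^r$. By (4), (5) and Corollary 4, the left side of (6) is at most
$$\sum_{1\le h\le K^2s/\theta}h^{12}\frac n{\binom sr}\ +\ e(2z)^r\sum_{h\ge1}h^{12}e^{-bzh^2}.$$
Since $n\le s^3$, the first sum is $O(s^{13+3-24})=O(s^{-8})$, which is at most $1/(4n)$. Since $zh^2\ge(1+z+h^2)/3$, the second term is $O(e^{-b/3})$, uniformly in $z$. This is at most $\frac14\exp(-\Phi^{1/3})$ when $\Phi_0$ is large, which proves (6).

Because (6) holds for all $f$, it applies to each $\tilde f_{T'}$, however that vector depends on $B$. Sum (6) over all $T'\in\binom Wr$ and apply Markov's inequality. As $\psi\ge0$, the family
$$\mathcal I=\Big\{T\in\tbinom Ar:\ \xi_T\in\mathcal C_T\Big\}$$
has size $m\ge\frac12\binom sr$.

**Step 2: either the residual reveals $A$, or $f_T$ correlates with $A$.** Fix $T\in\mathcal I$. Consider the image of $\mathcal C_T$ under the affine map $f\mapsto(1-f)\mathbf 1_{\Gamma(T)\cap W}$, where the product is coordinatewise. The image is convex, and its point of minimum norm is the image $y$ of $f_T$.

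By (1), the map sends $\xi_T$ to $\mathbf 1_A$. First-order optimality therefore gives $\langle y,\mathbf 1_A-y\rangle\ge0$. Hence
$$\|\mathbf 1_A-y\|^2\le\langle\mathbf 1_A-y,\mathbf 1_A\rangle=\langle f_T,\mathbf 1_A\rangle.$$
Since $X_T=\{v:y(v)\ge1/2\}$, it follows that $|X_T\triangle A|\le4\langle f_T,\mathbf 1_A\rangle$.

If $\langle f_T,\mathbf 1_A\rangle\le\kappa s/4$ for some $T\in\mathcal I$, we are done. So assume from now on that
$$\langle\tilde f_T,\mathbf 1_A\rangle\ge\kappa s/4-1\ge\kappa s/5\qquad\text{for all }T\in\mathcal I.$$

**Step 3: the Gram inequality.** By Cauchy–Schwarz,
$$\Big\|\sum_{T\in\mathcal I}\tilde f_T\Big\|^2\ge\frac{(m\kappa s/5)^2}{s}=4\theta sm^2.$$
The diagonal terms contribute at most $K^2s^2m$. Replacing $\tilde f_T$ by $f_T$ changes an inner product with $\tilde f_{T'}$ by at most $K$. Since $m=\Omega(s^{24})$,
$$2\sum_{\substack{T,T'\in\mathcal I\\T'<T}}\langle f_T,\tilde f_{T'}\rangle\ge4\theta sm^2-K^2s^2m-Km^2\ge3\theta sm^2.$$
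There are at most $m^2/2$ pairs in this sum. So the quantities $\langle f_T,\tilde f_{T'}\rangle/(\theta s)-1$ add up to at least $m^2$, and some $T\in\mathcal I$ accounts for at least $m$ of this total. Fix such a $T$. Then
$$\mathbb E_{A^r}F_T\ge\frac{r!\,m}{s^r}\ge\frac13,\qquad\qquad \mathbb E_{W^r}F_T^{12}\le\frac1J.\tag{7}$$
The second inequality follows from $f_T\in\mathcal C_T$ and (4).

**Step 4: from tuples to vertices.** Write $H=H_T$, and define $\rho>0$ by $\rho^r=J^{1/12}/4$. Suppose that $\mathbb E_{v\in A}H(U,v)\le\rho H(U)$ for all $U$ of length less than $r$. Iterating would give
$$\mathbb E_{A^r}F_T\le\rho^rH(\emptyset)\le\rho^rJ^{-1/12}=1/4,$$
contradicting (7). So some $U$ has $\mathbb E_{v\in A}H(U,v)>\rho H(U)$.

Since $H(U)^{12}=\mathbb E_{v\in W}H(U,v)^{12}$, we have $H(U)>0$. The function $g(v)=H(U,v)/H(U)$ satisfies $\mathbb E_Wg^{12}=1$ and $\mathbb E_Ag>\rho$. There is then a real $h\ge1$ with
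$$\Pr_{v\in A}\big[g(v)\ge h\rho/2\big]\ge h^{-2},$$
because otherwise $\mathbb E_Ag\le\frac\rho2+\frac\rho2\int_1^\infty h^{-2}\,dh=\rho$.

The set $W'=\{v\in W:g(v)\ge h\rho/2\}$ is a successor, and $|W'\cap S|\ge sh^{-2}$. By Markov's inequality, $|W'|\le w(h\rho/2)^{-12}$. Therefore
$$\frac{\Phi(W')}{\Phi(W)}\ge h^{-12}\Big(\frac{h\rho}2\Big)^{12}=2^{-13}J^{1/24}.\qquad∎$$

## 4. Proofs of the algorithmic results

### Proof of Theorem 1

Let $\varphi(x)=\exp(x^{1/4})$. Enlarge $\Phi_0$ so that all $x\ge\Phi_0$ satisfy
$$2^{-13}\lfloor\exp(x^{1/3})\rfloor^{1/24}\ge\varphi(x)\qquad\text{and}\qquad\varphi(\varphi(x))\ge2^x.$$
Choose a constant integer $a\ge1$ with $3p^a\Phi_0\le\varepsilon^2$. Put $\Delta=\log^*n-\log^*(k^2/n)$.

**The algorithm.**

1. Start with the family of all sets $\Gamma(U)$ with $|U|\le a$.
2. Repeat the following $27+2\Delta$ times. Run Round$(W,s,J)$ for every $W$ in the family with $|W|\ge r$ and all $s,J\in[n]$. For each guess $X$, add Clean$(X,s)$ to the output list if it is a $k$-clique. Then replace the family by the family of all successors.

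Each repetition enlarges the family by a fixed polynomial factor, so the running time is $n^{O(1+\Delta)}$.

**The initial potential.** Whp the initial family contains a set with potential at least $\max\{\Phi_0,k^2/n\}$. If $k^2\ge\Phi_0n$, take $V$. Otherwise $k=O(\sqrt n)$. In that case fix an $a$-subset $U\subseteq S$. Whp at most $2p^an$ columns of $B$ are all ones on $U$. Then $S\subseteq\Gamma(U)$ and $|\Gamma(U)|\le\min\{n,3p^an\}$, so $\Gamma(U)$ has the required potential.

**The number of rounds.** Assume the conclusions of Corollary 4 and Lemma 5. Starting from the set just found, follow the successors given by Proposition 6 until it gives a good guess. Each move to a successor multiplies the current potential $\Phi$ by at least $\min\{n^{1/25},\varphi(\Phi)\}$.

The potential increases and stays in $[1,n]$. So at most $25$ moves multiply it by $n^{1/25}$ or more. Any two of the other moves together increase $\log^*\Phi$ by at least one, so there are at most $2\Delta+1$ of them.

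A good guess therefore appears within $27+2\Delta$ rounds. By (5) and Lemma 5, Clean turns it into $S$. ∎

### Proof of Theorem 2(a)

In this range Theorem 1 runs in polynomial time. We prune its list as in [BKS23], keeping track of the constant.

Let $\ell=\lceil\log_{1/p}(n/(\kappa k))\rceil$. For a fixed $\ell$-subset of $S$, the expected number of columns of $B$ that are all ones on it is at most $\kappa k$. By a Chernoff bound, with probability at least $1-n^\ell e^{-\kappa k/3}=1-o(1)$, no $\ell$-subset has $2\kappa k$ such columns.

A $k$-clique $Q\ne S$ contains a vertex outside $S$. By Lemma 5, $|Q\cap S|\le(p+\kappa)k$, so $|Q\setminus S|\ge3\kappa k$. It follows that $|Q\cap S|<\ell$.

Remove duplicates from the list. Then discard every clique that meets another listed clique in at least $\ell$ vertices. The clique $S$ survives. Suppose that $m$ cliques remain and that vertex $v$ lies in $d_v$ of them. Then
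$$\frac{(mk)^2}n\le\sum_vd_v^2\le mk+m^2\ell.$$
Since $n\ell\le(1+o(1))k_*^2<k^2$, this gives $m\le\dfrac{n/k}{1-n\ell/k^2}$, as required. ∎

## 5. The lower bound

We construct a graph with many exchangeable $k$-cliques and show that the cut of a typical one fits inside $B$.

A *$q$-random* subset includes each element independently with probability $q$. The following coupling uses thinning, in the spirit of [LSS97] and [Rio22].

**Lemma 7.** Let $(X_i)_{i\in\mathcal J}$ be finitely many subsets of a finite set $A$. Suppose that each has size at most $\ell$ and meets at most $D$ of the others, where $D\ge1$. Let $\pi\le p^\ell/(4D)$. Then a $\pi$-random $M\subseteq\mathcal J$ can be coupled with a $p$-random $R\subseteq A$ so that $X_i\subseteq R$ for all $i\in M$.

*Proof.* Put $\lambda=1/(2D)$. Let $Y_i$ be $\mathbf 1[X_i\subseteq R]$ times an independent Bernoulli$(\lambda)$ variable. Fix $i$ and a possible value $y$ of $Y_{-i}=(Y_j)_{j\ne i}$. Let $\omega(R)=\Pr[Y_{-i}=y\mid R]$, which is a product over $j\neq i$.

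Adding $X_i$ to $R$ can decrease only those factors with $y_j=0$ and $X_j\cap X_i\ne\emptyset$. Each of them is multiplied by at least $1-\lambda$. Hence $\omega(R\cup X_i)\ge(1-\lambda)^D\omega(R)\ge\omega(R)/2$, and
$$\Pr[Y_i=1,\ Y_{-i}=y]=\lambda p^{|X_i|}\,\mathbb E\,\omega(R\cup X_i)\ge\pi\Pr[Y_{-i}=y].$$

Order $\mathcal J$. By averaging, $q_i:=\Pr[Y_i=1\mid Y_j,\ j<i]\ge\pi$. When $Y_i=1$, put $i$ into $M$ with probability $\pi/q_i$. Given the past, each $i$ then enters $M$ with probability exactly $\pi$. ∎

### Proof of Theorem 2(b)

Let $\ell=\frac{1-\delta}2\log_{1/p}n$. Then $p^\ell=n^{-(1-\delta)/2}$ and $k^2/n\le(1-\delta)\ell$. By a Chernoff bound, there is $c_1=c_1(p,\delta)>0$ such that a binomial variable with mean at most $(1-\delta/2)\ell$ exceeds $\ell-1$ with probability at most $n^{-c_1}$. Set
$$\gamma=\min\{c_1,\delta\}/20,\qquad t=n^{2\gamma},\qquad d=\lceil tn/k\rceil.$$
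Note that $t^4=o(n^{c_1})$ and $t^4=o(k)$.

**The construction.** Divide $n$ vertices into $k$ *spare* vertices, $\lfloor\delta n/4\rfloor$ *pool* vertices, and $n_0\ge(1-\delta/2)n$ *core* vertices. Put $\pi=(1-t^{-2})k/n_0$, so that $d\pi=\Theta(t)$.

Give each core or pool vertex $v$ an independent $\pi$-random set of labels $M_v\subseteq[d]$. Let $A_i$ be the set of core vertices with label $i$. Call a core vertex *crowded* if it lies in some $A_i\cap A_j$, $i\ne j$, of size greater than $\ell$. Let $A_i^-$ be the set of uncrowded vertices of $A_i$. Each pool vertex with $M_v\ne\emptyset$ *chooses* one of its labels uniformly at random.

Call $i$ *usable* if $|A_i^-|\le k$ and at least $k-|A_i^-|$ pool vertices choose $i$. For usable $i$, extend $A_i^-$ to a $k$-set $S_i$ by adding a uniformly random subset of those pool vertices. Let $G_0$ be the union of the cliques on the sets $S_i$. These sets are distinct, since any two share at most $\ell$ vertices. The construction is symmetric in the labels.

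**Label 1 is usable whp.** By Chebyshev's inequality, whp $k-2k/t^2\le|A_1|\le k$.

Condition on the labels of a core vertex $v$. For two of its labels $i\ne j$, the count $|A_i\cap A_j|-1$ is binomial with mean at most $k^2/n_0\le(1-\delta/2)\ell$. So $v$ is crowded with conditional probability at most $|M_v|^2n^{-c_1}$. The expected number of crowded vertices in $A_1$ is therefore $O(kt^2n^{-c_1})=o(k/t^2)$.

Hence whp $0\le k-|A_1^-|\le3k/t^2$. The number of pool vertices choosing label $1$ is binomial with mean $\Theta(k/t)$, so whp there are enough of them.

**The cut of $S_1$ fits inside a random matrix.** Condition on $A_1$ and on the labels of its vertices. Whp $|A_1|\le k$ and each of these vertices has at most $2d\pi$ labels. Assume this event.

Put $X_i=A_1\cap A_i$ and $\mathcal J=\{i\ne1:|X_i|\le\ell\}$. Each $X_i$ with $i\in\mathcal J$ meets at most $D=\lceil2d\pi\ell\rceil$ of the others. Moreover,
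$$\pi=n^{-1/2+o(1)}\le n^{-1/2+\delta/2-2\gamma-o(1)}=\frac{p^\ell}{4D}.$$
For the core and pool vertices $v\notin A_1$, the sets $M_v\cap\mathcal J$ are still independent and $\pi$-random. Lemma 7 couples them with independent $p$-random sets $R_v\subseteq A_1$ such that $X_i\subseteq R_v$ whenever $i\in M_v\cap\mathcal J$.

The indicators of the sets $R_v$ are the columns of a matrix with at most $k$ rows and at most $n-k$ columns. Pad it with fresh Bernoulli$(p)$ entries to a $k\times(n-k)$ matrix $B^0$. If the event assumed above fails, draw all of $B^0$ afresh. In either case $B^0$ has independent Bernoulli$(p)$ entries.

Suppose that label $1$ is usable, and consider an edge $uv$ of $G_0$ with $u\in S_1$ and $v\notin S_1$. It lies in some $S_i$ with $i\ne1$.

- Pool vertices lie in at most one of the cliques, so $u$ is an uncrowded vertex of $X_i$. Hence $i\in\mathcal J$.
- We have $i\in M_v$. Also $v\notin A_1$, since vertices of $A_1\setminus S_1$ are crowded and hence isolated.

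Thus $u\in R_v$. So, on an event $\mathcal E$ of probability $1-o(1)$, there is a bijection $\beta$ from the vertices of $G_0$ to the rows and columns of $B^0$ that maps $S_1$ onto the rows and maps every cut edge to an entry equal to $1$. Outside $\mathcal E$, let $\beta$ be any bijection.

**The adversary.** Let $\sigma$ be an independent uniform bijection from the rows and columns of $B^0$ to $V$. Let $S$ be the image of the rows, and let $B$ be the relabelled matrix. Then $(S,B)$ has the distribution required by the model.

On $\mathcal E$, put $G=\sigma\beta(G_0)$. Otherwise, let the only edges of $G$ be those inside $S$. The graph $G$ is always admissible. The adversary samples it from its conditional distribution given $(S,B)$.

The bijection $\sigma\beta$ is uniform and independent of the construction of $G_0$. Let $\mathcal L$ be any algorithm that outputs at most $n^\gamma\cdot n/k$ sets. By symmetry of the labels,
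$$\Pr[S\in\mathcal L(G)]\le o(1)+\frac1d\sum_{i=1}^d\Pr\big[i\text{ is usable and }\sigma\beta(S_i)\in\mathcal L(\sigma\beta(G_0))\big].$$
The sets $S_i$ are distinct, so the sum is at most $n^\gamma\cdot n/k$. Since $d\ge n^{2\gamma}\cdot n/k$, the right side is $o(1)$. ∎
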